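\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\lf}{\mathfrak l}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}

\begin{document}
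\title[Picard series for NLS with random data]{Convergence of the Picard series for nonlinear Schr\"odinger equations with random data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Deng, Nahmod and Yue proved that the Wick-ordered nonlinear Schr\"odinger equation on $\T^d$ with Gaussian data is almost surely locally well-posed whenever the data are subcritical for the probabilistic scaling. We give a short, self-contained proof by showing that, after a gauge transform, the Picard series converges absolutely. The induction carries a single family of operator norms, and the tools are the matrix Poincar\'e inequality and an elementary lattice point count.

We also show that the formula for the limiting nonlinearity in the original statement can fail near the critical exponent, and we prove a corrected formula in the whole subcritical range.
\end{abstract}
\maketitle
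\tableofcontents

\section{Introduction}
Random data can make a dispersive equation solvable far below the regularity that the deterministic theory requires. For the periodic Schr\"odinger equation with a power nonlinearity, Deng, Nahmod and Yue \cite{DNY} reached every regularity above the probabilistic scaling exponent. They build the solution scale by scale from a hierarchy of random tensors.

The aim of this paper is to obtain their result by summing the Picard series. The argument has no ansatz, no remainder found by contraction, no algebra of merged and trimmed tensors, and no selection algorithm. It invokes no result of \cite{DNY}. The only substantial facts quoted are a standard Duhamel estimate, the divisor bound, and the tail bound for matrix Gaussian series.

The series also shows that one auxiliary assertion of \cite[Theorem 1.1]{DNY} needs to be corrected. We explain this after the statements.

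\subsection{Setup and main results}
Let $d\ge1$, let $p\ge3$ be odd, and suppose $(d,p)\ne(1,3)$. The torus $\T^d=(\mathbb R/2\pi\Z)^d$ carries the normalized measure. Let $g_k$ be independent standard complex Gaussians, and put
\[
f=\sum_{k\in\Z^d}\frac{g_k}{\jb k^\alpha}e^{ik\cdot x},\qquad \alpha=s+\frac d2,\qquad s>s_{pr}:=-\frac1{p-1}.
\]
For dyadic $N\ge1$, let $\Pi_N$ be the projection onto $\jb k\le N$. Write $f_N=(\Pi_N-\Pi_{N/2})f$ and $\sigma_N=\E\|\Pi_Nf\|_{L^2}^2$. The Wick powers are $W^{2r}=H_{r,r}$ and $W^{2r+1}=H_{r+1,r}$, where
\begin{equation}\label{wick}
H_{a,a'}(u;\sigma)=\sum_{j\ge0}(-1)^jj!\binom aj\binom{a'}j\sigma^ju^{a-j}\bar u^{a'-j}.
\end{equation}
Let $u_N$ solve
\begin{equation}\label{trunc}
(i\partial_t+\Delta)u_N=\Pi_NW^p(u_N;\sigma_N),\qquad u_N(0)=\Pi_Nf.
\end{equation}
This finite system conserves the $L^2$ norm, so $u_N$ exists for all time.

\begin{thm}\label{main}
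There are $\theta,C>0$, depending only on $(d,p,s)$, with the following property. For every small $\tau>0$ there is an event $Z$ with $\mathbb P(Z)\le Ce^{-\tau^{-\theta}}$ outside which the following statements hold on $J=[-\tau,\tau]$.

\textup{(1)} The sequence $u_N$ converges to a limit $u$ in $C^0_tH^{s'}_x(J)$ for every $s'<s$.

\textup{(2)} Let $\Phi_N(t)=\|\Pi_Nu(t)\|_{L^2}^2-\|\Pi_Nf\|_{L^2}^2$. The limits
\begin{equation}\label{corrected}
W^p(u):=\lim_{N\to\infty}W^p(u_N;\sigma_N)=\lim_{N\to\infty}W^p(\Pi_Nu;\sigma_N+\Phi_N)
\end{equation}
exist as spacetime distributions and agree. They are unchanged if $\Pi_N$ is applied to each term. The function $u$ solves $(i\partial_t+\Delta)u=W^p(u)$ with $u(0)=f$. If $s>s_{pr}/2$, then also
\begin{equation}\label{literal}
W^p(u)=\lim_{N\to\infty}W^p(\Pi_Nu;\sigma_N)=\lim_{N\to\infty}\Pi_NW^p(\Pi_Nu;\sigma_N).
\end{equation}

\textup{(3)} For a real continuous function $\phi(t)$, the function $e^{i\phi}u$ is the sum of the absolutely convergent series \eqref{series} of explicit multilinear Gaussian expressions. Given $s_1\ge0$ and $0<\delta_0<1$, there is $m_0$ such that the series regroups as
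\begin{equation}\label{expansion}
u_k(t)=e^{-i\phi(t)}\bigg(\sum_N\sum_{m\le m_0}\sum_{\zeta\in\{\pm\}^m}\sum_{k_1,\dots,k_m}h^{N,\zeta}_{kk_1\cdots k_m}(t)\prod_{j=1}^m\frac{g_{k_j}^{\zeta_j}}{\jb{k_j}^\alpha}+\mathcal R_k(t)\bigg).
\end{equation}
Here $g^+=g$, $g^-=\bar g$, $N^{\delta_0}/2<\jb{k_j}\le N$ and $\mathcal R\in C^0_tH^{s_1}_x$. The tensors $h^{N,\zeta}$ depend only on the moduli $|g_k|$ and on the $g_k$ with $\jb k\le N^{\delta_0}$.
\end{thm}

\begin{thm}\label{counter}
Let $p=3$ and $d\ge4$, and let $s-s_{pr}>0$ be sufficiently small. Then, almost surely outside $Z$, neither limit in \eqref{literal} exists.
\end{thm}

\begin{rem}
Theorem \ref{main} contains every assertion of \cite[Theorem 1.1]{DNY} except one: there, \eqref{literal} is claimed for all $s>s_{pr}$. Theorem \ref{counter} shows that this cannot hold. In \cite[Section 8.1]{DNY} the Wick power of $\Pi_Nu$ is expanded using the conserved mass of $u_N$. The two masses differ by $\Phi_N$, so that computation leads to \eqref{corrected} instead. The convergence of $u_N$ is not affected. Apart from Theorem \ref{counter}, we do not decide when \eqref{literal} holds for $s\le s_{pr}/2$. Our references to \cite{DNY} are to the arXiv version of June 2020.
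\end{rem}

\subsection{Earlier works}
The subject begins with Bourgain \cite{Bo}; see \cite{OT} for a recent account. Conditioning on low frequencies to keep the high ones independent was developed by Bringmann \cite{Br1} and in \cite{DNY1,DNY}.

Several ingredients below come from those last two papers, and are proved again here. They are the gauge transform with its cancellation of pairings, the operator norms of tensors, the three-frequency count \cite[Lemma 4.5]{DNY}, and the idea of counting partial sums of frequencies. The use of the lowest frequency in a fully contracted group is also from \cite{DNY}. The reduction to finitely many Galilean blocks is a version of \cite[Claim 4.16]{DNY}, which goes back to \cite{DH}.

Bringmann \cite{Br2} and Kaneshiro \cite{Ka} simplified one step of \cite{DNY}, the abstract random tensor estimate, by means of the noncommutative Khintchine inequality. Poincar\'e inequalities have replaced diagrams in parabolic problems, for instance in \cite{LOTT} and, for Picard terms with random data, in \cite{CM}. Wick products of non-Gaussian variables are classical; see \cite{LM}. Convergent tree series for a one-dimensional Schr\"odinger equation appear in Christ \cite{Ch}, and descending to the heaviest child is the heavy path decomposition of \cite{ST}. As far as we know, the one-node estimate of Section \ref{moments}, the summation in Section \ref{resum}, and Theorem \ref{counter} are new.

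\section{Overview of the proof}
The terms of the Picard series are indexed by trees whose leaves carry dyadic frequencies. Follow the path from the root to any leaf. The term is then a product of linear operators applied to that leaf, each built from the branches that leave the path at one node. So the norms of these operators control both the term and its first derivatives in the Gaussians.

Conversely, those two pieces of information control the next operator. We freeze the Gaussians below a threshold $L$ and apply the Poincar\'e inequality to each dyadic martingale difference. Once the frequencies above $M$ are averaged out, the remaining factors have total frequency about $M$ at most. The martingale decomposition therefore yields a chain of constraints on partial sums, which is easy to count. This takes the place of the selection algorithm of \cite{DNY}.

The resulting bound loses a power of $L$ for each leaf above $L$. If the tree has few leaves compared with the logarithm of its top frequency, some choice of $L$ makes the loss harmless. If it has many, a crude deterministic bound is enough.

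Sections \ref{defs} and \ref{ests} contain the definitions and two preliminary estimates. The main bound is stated in Section \ref{apriori} and proved in Sections \ref{moments}--\ref{resum}. Section \ref{proofs} deduces both theorems.

\section{Preliminaries I: Definitions}\label{defs}
\subsection{Parameters and norms}
Put $\eps_0=s-s_{pr}$ and fix $0.99\eps_0<\eps<\eps'<\eps_0$. When $s>s_{pr}/2$ we have $\eps_0>-s$, and we also require $\eps>-s$. Set $\beta=\alpha-\eps'$. Since $d(p-1)\ge4$,
\begin{equation}\label{beta}
\frac d2-\beta=\frac1{p-1}-(\eps_0-\eps'),\qquad 4\beta>d.
\end{equation}
Fix $\kappa>0$ much smaller than $\min(1,\eps_0-\eps')$, and let $b=\frac12+\kappa$ and $b'=\frac12-2\kappa$. Constants may depend on these parameters, except that in an exponent $C\kappa$ the constant depends only on $(d,p,s)$.

We use functions that are $2\pi$-periodic in time, and write
\[
v=\sum_{(k,\lambda)\in\Z^{d+1}}\hat v(k,\lambda)e^{i(k\cdot x-|k|^2t+\lambda t)},\qquad
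\|v\|_{X^{s_1,b_1}}=\|\jb k^{s_1}\jb\lambda^{b_1}\hat v\|_{\ell^2},\qquad X^{b_1}=X^{0,b_1}.
\]
Let $\|F\|_Y=\sup_{\nu\in\Z}\|e^{i\nu t}F\|_{X^{-b'}}$. This norm dominates $\|F\|_{X^{-b'}}$ and $\sup|\hat F|$, and is dominated by $\|F\|_{L^2}$.

Let $\chi$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $|t|\le\pi$ put
\[
\cI_\tau F=-i\chi(t/\tau)\int_0^te^{i(t-t')\Delta}F(t')\,dt'.
\]
The standard estimate $\|\chi(t/\tau)\int_0^th\|_{H^b}\lesssim\tau^{1-b-b'}\|h\|_{H^{-b'}}$ of \cite[Lemma 2.1]{GTV} lets us write $\cI_\tau=C_0\tau^\kappa\cI$, where $\cI:X^{s_1,-b'}\to X^{s_1,b}$ has norm at most $1$.

\subsection{The gauge transform}
Consider frequencies $k_j$ with signs $\zeta_j$. A \emph{pairing} is a pair $\{i,j\}$ with $\zeta_i=-\zeta_j$ and $k_i=k_j$. It is \emph{bare} if no third index has the same frequency. Let $\mathfrak c(\vec k)=\sum_{\mathcal P}(-1)^{|\mathcal P|}$, summed over all families $\mathcal P$ of disjoint pairings, including the empty one. If there is a bare pairing, adding or removing it reverses the sign, so $\mathfrak c(\vec k)=0$.

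For odd $q$, with $\zeta_j=(-1)^{j+1}$, define
\begin{align*}
\cN_q(v_1,\dots,v_q)_{k_0}&=\sum_{\zeta_0k_0+\dots+\zeta_qk_q=0}\mathfrak c(k_0,\dots,k_q)\prod_{j=1}^q(v_j)_{k_j}^{\zeta_j},\\
\cG_{q-1}(v_1,\dots,v_{q-1})&=\sum_{\zeta_1k_1+\dots+\zeta_{q-1}k_{q-1}=0}\mathfrak c(k_1,\dots,k_{q-1})\prod_{j=1}^{q-1}(v_j)_{k_j}^{\zeta_j}.
\end{align*}
Inserting $\sigma=\|u\|_{L^2}^2=\sum|u_k|^2$ in \eqref{wick} gives
\[
\cG_{q-1}(u)=\int W^{q-1}(u;\|u\|_{L^2}^2)\,dx,\qquad W^q(u;\|u\|_{L^2}^2)=\cN_q(u)+\tfrac{q+1}2\cG_{q-1}(u)u.
\]
In particular $\cN_1=0$. The $H_{a,a'}$ have generating function $e^{\bar zu+z\bar u-\sigma|z|^2}$, so there are real constants $a_q$ such that, with $\mu=\|u\|_{L^2}^2-\sigma$,
\begin{gather}
W^p(u;\sigma)=\cN(u;\mu)+\cG(u;\mu)u,\label{split}\\
\cN(u;\mu)=\sum_{3\le q\le p}a_q\mu^{\frac{p-q}2}\cN_q(u),\qquad
\cG(u;\mu)=\sum_{1\le q\le p}\tfrac{q+1}2a_q\mu^{\frac{p-q}2}\cG_{q-1}(u).\notag
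\end{gather}
Let $\mu_N=\|\Pi_Nf\|_{L^2}^2-\sigma_N$. By conservation of mass, $u_N=e^{-i\phi_N}v_N$, where
\begin{equation}\label{gauged}
(i\partial_t+\Delta)v_N=\Pi_N\cN(v_N;\mu_N),\quad v_N(0)=\Pi_Nf,\qquad \phi_N(t)=\int_0^t\cG(v_N;\mu_N)\,dt'.
\end{equation}
Since $4\alpha>d$, the martingale $\mu_N$ converges almost surely to a limit $\mu_\infty$, and $\mathbb P(\sup_N|\mu_N|>K)\le Ce^{-K/C}$.

\subsection{Trees and forests}
\begin{df}
A \emph{tree} is a finite ordered rooted tree in which every node (non-leaf) has an odd number $q\in[3,p]$ of children. Each leaf $\lf$ carries a dyadic frequency $N_\lf$, and each node carries a cutoff $R\in\{1,2,4,\dots,\infty\}$. Define
\[
v_\lf=e^{it\Delta}f_{N_\lf},\qquad v_\cT=\Pi_R\cI\cN_q(v_{\cT_1},\dots,v_{\cT_q}),
\]
where $\cT_j$ are the subtrees at the children of the root and $R$ is its cutoff.

An \emph{open forest} $\cF$ is a list of $q-1$ trees together with a choice of operator $\cM_\cF$. This is either $\psi\mapsto\cN_q(v_{\cT_1},\dots,\psi,\dots,v_{\cT_{q-1}})$, with $\psi$ in any one position, or $\psi\mapsto\cG_{q-1}(v_{\cT_1},\dots,v_{\cT_{q-1}})\psi$. A \emph{full forest} is a list of $q$ trees, and $F_\cF=\cN_q(v_{\cT_1},\dots,v_{\cT_q})$. In the two cases we put
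\[
\|\cF\|=\|\cM_\cF\|_{X^b\to Y},\qquad\text{respectively}\qquad\|\cF\|=\|F_\cF\|_{X^{s-\eps',-b}}.
\]
The number of leaves of a tree or forest is denoted by $n$, and their largest frequency by $N_*$.
\end{df}

We record three immediate properties.

\emph{Momentum.} Each $\hat v_\cT(k,\lambda)$, and likewise $\hat F_\cF(k,\lambda)$, is a polynomial whose monomials $\prod_\lf g_{k_\lf}^{\zeta_\lf}$ satisfy
\begin{equation}\label{momentum}
\textstyle\sum_\lf\zeta_\lf k_\lf=k,\qquad\sum_\lf\zeta_\lf=1,\qquad N_\lf/2<\jb{k_\lf}\le N_\lf.
\end{equation}
In particular $\jb k\le nN_*$.

\emph{Paths.} Fix a leaf $\lf$ of $\cT$. At each node on the path from the root to $\lf$, the children off the path form an open forest, which we call a \emph{side forest}. Then $v_\cT$ is obtained by applying the operators $\Pi_R\cI\cM_{\cF_i}$ of the side forests successively to $v_\lf$. Let $P_\lf=\prod_i\|\cF_i\|$. Let $\nabla_M$ be the derivative in the real and imaginary parts of the $g_k$ with $M/2<\jb k\le M$. By the product rule,
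\begin{equation}\label{path}
\|v_\cT\|_{X^b}\le P_\lf\|f_{N_\lf}\|_{L^2},\qquad
\|\nabla_Mv_\cT\|_{\ell^2\to X^b}\lesssim M^{-\alpha}\sum_{\lf:N_\lf=M}P_\lf.
\end{equation}
The same holds for $F_\cF$, with $Y$ in place of $X^b$, on regarding a full forest as the children of a root.

\emph{Crude bound.} Young's inequality gives $\|\cM_\cF\|_{L^2\to L^2}\lesssim\prod_j\|\hat v_{\cT_j}\|_{\ell^1}$. Hence, with $C=C(d,p,s)$,
\begin{equation}\label{crude}
\|\cF\|\lesssim(nN_*)^C\prod_j\|v_{\cT_j}\|_{X^b}.
\end{equation}
For a full forest the right side also bounds $\|F_\cF\|_{X^{s-\eps',0}}$.

\section{Preliminaries II: Estimates}\label{ests}
\subsection{The matrix Poincar\'e inequality}
\begin{lem}\label{poincare}
Let $F$ be a polynomial in independent standard real Gaussians $x_i$, with values in the $d_1\times d_2$ complex matrices. Let $G$ be the larger of the operator norms of the block row and the block column formed by the $\partial_iF$. Then for $r\ge2$,
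\[
\big\|\,\|F-\E F\|\,\big\|_{L^r}\lesssim\sqrt{r+\log(d_1+d_2)}\;\|G\|_{L^r}.
\]
\end{lem}
\begin{proof}
We use the rotation argument of Maurey and Pisier \cite{Pi}. Let $x'$ be an independent copy of $x$, and differentiate $F(x\cos t+x'\sin t)$ for $0\le t\le\pi/2$. By Jensen's inequality and rotation invariance, the left side is at most $\frac\pi2$ times the $L^r$ norm of $\|\sum x_i'\partial_iF(x)\|$. Given $x$, this quantity exceeds $t$ with probability at most $(d_1+d_2)e^{-t^2/2G^2}$, by \cite[Theorem 4.1.1]{Tr}. Integrate in $t$.
\end{proof}

\subsection{Counting}
\begin{lem}\label{count}
Fix signs $\zeta_j$ and the values of $\sum\zeta_jk_j$ and $\sum\zeta_j|k_j|^2$, and count the solutions without pairings. For two frequencies, with $k_1$ in a given ball of radius $M\ge1$, there are $O(M^{d-1})$. For three frequencies, with $k_1,k_3$ in given balls of radii $M,M'\ge1$, there are $O((MM')^{d-1+\kappa})$.
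\end{lem}
\begin{proof}
In the first case $k_1$ lies on a sphere or a hyperplane.

In the second case, assume $M\le M'$ and start with $d=1$. Two variables $x,y$ of equal sign lie in a box of side $O(M')$ and satisfy $Q(x-x_0,y-y_0)=A$, with $3x_0,3y_0\in\Z$. Here either $Q=X^2+XY+Y^2$, or $Q=XY$ and $A\ne0$ because there is no pairing. If there are three solutions, they are not collinear. Subtracting their equations then locates $(x_0,y_0)$ within $O(M'^3)$ of the box. So $|A|\lesssim M'^6$, and the divisor bound in $\Z[e^{2\pi i/3}]$ or $\Z$ gives $O(M'^\kappa)$ solutions.

Let $d\ge2$. If some coordinate of the triple has no pairing, fix the other coordinates and use the case $d=1$. Otherwise choose a pairing in each coordinate. Its common value is the only freedom in that coordinate. It has $O(M')$ choices, and only $O(M)$ if the pairing involves $k_1$. The latter happens at least once, since $\{2,3\}$ is not a pairing. This gives $O(MM'^{d-1})$ solutions.
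\end{proof}

\begin{df}
Let $m\le p-1$. Let $T$ be a function of variables $\xi_j=(k_j,\lambda_j)\in\Z^{d+1}$, indexed by $j\in\{1,\dots,m,\inn,\out\}$ and carrying signs $\zeta_j$. We call $T$ \emph{admissible} if, for some $\nu\in\Z$ and some $\gamma\ge0$ with $\|\gamma\|_{\ell^2(\Z^d)}\le1$, it is supported where $\sum\zeta_jk_j=0$ and $\sum\zeta_j(\lambda_j-|k_j|^2)=\nu$, and
\begin{equation}\label{admissible}
|T|\le\jb{\lambda_\out}^{-b'}\prod_{j\ne\out}\jb{\lambda_j}^{-b}\prod_{\{i,j\}}\gamma(k_j).
\end{equation}
The last product is over the bare pairings other than $\{\inn,\out\}$.

Any partition $(I,O)$ of the indices with $\inn\in I$ and $\out\in O$ turns a tensor into a matrix. We write $\|T\|_*$ for the largest operator norm of these matrices.
\end{df}

\begin{lem}\label{chain}
Let $T$ be admissible and supported where $|\zeta_1k_1+\dots+\zeta_jk_j|\le M_j$ for $1\le j\le m$, with $M_j\ge1$. Put $M_0=M_{m+1}=1$ and $\Gamma=\max_jM_jM_{j+1}$. Then
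\[
\|T\|_*\lesssim\Gamma^{-1/2}\prod_{j=1}^mM_j^{d/2+C\kappa}.
\]
\end{lem}
\begin{proof}
Fix $(I,O)$. Let $A_O$ be the product of the factors in \eqref{admissible} that involve only indices in $O$, and define $A_I$ likewise. By Cauchy--Schwarz, the squared norm is at most
\[
\Big(\sup_{\xi_I}\sum_{\xi_O}A_O^2\Big)\Big(\sup_{\xi_O}\sum_{\xi_I}A_I^2\Big),
\]
with sums over the support of $T$.

Fix $\xi_I$, and list $O$ as $j_1<\dots<j_a$ followed by $\out$. The partial sums $\zeta_{j_1}k_{j_1}+\dots+\zeta_{j_i}k_{j_i}$ lie in fixed balls of radii $M_{j_i}$, and they determine all frequencies in $O$. So these frequencies have $O(X)$ values, where $X=\prod_iM_{j_i}^d$. Let $\Omega=\sum_O\zeta_j|k_j|^2$. The sum over the $\lambda_j$ is $O(\jb{\Omega-\Omega_0}^{-2b'})$ for a fixed $\Omega_0$. As $\Omega$ takes $O(X)$ values, we may fix it at a cost of $X^{1-2b'}=X^{4\kappa}$.

Now fix all partial sums except one, or except two consecutive ones. Then only two, respectively three, frequencies vary. Lemma \ref{count} counts the solutions with no pairing among them. If two of them are paired, the third, when present, is fixed. Either their common value equals a fixed frequency, or the pairing is bare and carries the weight $\gamma^2$. So these solutions contribute $O(1)$.

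Compared with $X^{1+C\kappa}$, we can therefore save any one factor $M_{j_i}$, or any product $M_{j_i}M_{j_{i+1}}$. The same is true for $I$. Two indices $j,j+1$ are either on different sides or consecutive on the same side, so the total saving is at least $\Gamma$.
\end{proof}

\section{The a priori estimate}\label{apriori}
Give each leaf the \emph{size} $z_\lf=1+\log N_\lf$. Let $K$ be large and $0<c<1/2$. For a set $\cS$ of leaves put
\[
S(\cS)=\sum_{\lf\in\cS}z_\lf,\qquad w(\cS)=e^{-S(\cS)^{1-c}}\prod_{\lf\in\cS}KN_\lf^{-\eps}.
\]
We identify a tree or forest with its set of leaves when convenient. By concavity,
\begin{equation}\label{super}
w(\cS)w(\cS')\le w(\cS\cup\cS')\qquad\text{for disjoint }\cS,\cS'.
\end{equation}

\begin{prop}\label{key}
There are $c,\theta>0$ such that, for all large $K$ and uniformly in $\tau$, the following bounds hold outside an event of probability at most $Ce^{-K^\theta}$:
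\begin{equation}\label{keybounds}
\|f_M\|_{L^2}\le K^{1/2}M^{-s}\ \text{ for every }M,\qquad \|\cF\|\le w(\cF)\ \text{ for every forest }\cF.
\end{equation}
\end{prop}

Let $\Omega_L$ be the event that \eqref{keybounds} holds for all $M\le L$ and all forests with $N_*\le L$. It depends only on the $g_k$ with $\jb k\le L$. Since $\eps<\eps'$, for $K$ large in terms of $c$ the first bound in \eqref{keybounds} implies
\begin{equation}\label{leaf}
\|f_{N_\lf}\|_{L^2}\le K^{-1/3}N_\lf^{d/2-\beta}w(\{\lf\}).
\end{equation}

\section{Moment estimates}\label{moments}
In this section $L\ge2$ is dyadic, $\rho\ge L^2$, and the $g_k$ with $\jb k\le L$ are fixed. For $M\ge L$, let $\E_M$ be the average over the $g_k$ with $\jb k>M$. Put $\E=\E_L$ and $\delta_M=\E_M-\E_{M/2}$.

A leaf is \emph{high} if $N_\lf>L$ and \emph{low} otherwise. A tree is high or low if all its leaves are, and \emph{mixed} otherwise. The forests to be estimated satisfy
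\begin{equation}\label{regime}
n\le L<N_*\le e^L.
\end{equation}
For a set $\cS$ of leaves and a random variable $X$, let $[X]_\cS=(\E|X|^{\rho/|\cS|})^{|\cS|/\rho}$. All these exponents lie in $[L,\rho]$. H\"older's inequality reads $[XY]_{\cS\cup\cS'}\le[X]_\cS[Y]_{\cS'}$ for disjoint sets. Constants in this section do not depend on $c$ or $K$.

\subsection{One node}
\begin{prop}\label{node}
Let $\cF$ be an open forest satisfying \eqref{regime}, with trees $\cT_1,\dots,\cT_m$, and let $v_j=v_{\cT_j}$. Suppose that
\begin{equation}\label{hyp}
\big[\|\nabla_Mv_j\|\big]_{\cT_j}\le A_jM^{-\beta}\quad(M>L),\qquad
\big[\|v_j\|_{X^b}\big]_{\cT_j}\le
\begin{cases}A_j(\min_{\lf\in\cT_j}N_\lf)^{d/2-\beta}&\text{if $\cT_j$ is high},\\ A_j&\text{otherwise}.\end{cases}
\end{equation}
Then $[\|\cF\|]_\cF\le\rho^C\prod_jA_j$.
\end{prop}
\begin{proof}
Let $V_j(\xi)=\jb\lambda^b\hat v_j(\xi)^{\zeta_j}$, where $\zeta_j$ is the sign of the position of $v_j$. The operator $e^{i\nu t}\cM_\cF:X^b\to X^{-b'}$ has matrix $T(V_1\cdots V_m)$. Here $T(\cdot)$ denotes contraction over the indices of the argument, and $T$ is a constant multiple of an admissible tensor with $\gamma=0$.

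\emph{Step 1: finite matrices.} Delete the entries of $T$ in which some $|\lambda_j|>R$, where $R=N_*^C$. By the Young inequality behind \eqref{crude}, the error is $O(R^{-\kappa}N_*^{C'}\prod\|v_j\|_{X^b})$, uniformly in $\nu$. This is acceptable by \eqref{hyp} if $C$ is large.

The matrix is supported in $|\zeta_\out k_\out+\zeta_\inn k_\inn|\le R$. Its norm is therefore controlled by the supremum over $h\in\Z^d$ of the norms of the blocks
\[
\zeta_\out k_\out=h+x,\qquad\zeta_\inn k_\inn=-h+y,\qquad|x|,|y|\le CR.
\]
We claim that only $R^C$ different blocks occur as $(h,\nu)$ varies. If $|h|\lesssim R$, the block vanishes unless $|\nu|\lesssim R^2$. For larger $h$, the coefficient $\mathfrak c$ does not depend on $h$. Then $(h,\nu)$ enters only through an integer-valued affine function $\ell(x,y)$ in the second support condition, and entries with $|\ell(x,y)|>CR^2$ vanish. So the block is determined by the lattice points of the graph of $\ell$ in a fixed box. That set is the intersection of the box with its own affine span, so it is determined by at most $2d+1$ of its points. The claim follows.

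Since $\rho/n\ge\log N_*$, a maximum of $R^C$ random variables costs only a constant in $[\,\cdot\,]_\cF$. It thus suffices to treat one tensor $T$ whose variables range over sets of cardinality $N_*^C$. Lemma \ref{poincare} then applies with a constant at most $\rho^C$.

\emph{Step 2: cumulants.} For $B\subset\{1,\dots,m\}$, let $\wick{V_B}$ and $\cK_B$ be the coefficients of $\prod_{j\in B}t_j$ in the formal series
\[
e^{\sum t_jV_j(\xi_j)}\big/\E e^{\sum t_jV_j(\xi_j)}\qquad\text{and}\qquad\log\E e^{\sum t_jV_j(\xi_j)}.
\]
These are the Wick product and the cumulant. Directly from the definition,
\begin{equation}\label{cumulant}
V_1\cdots V_m=\sum\wick{V_{B_0}}\prod_{i\ge1}\cK_{B_i},
\end{equation}
summed over all subsets $B_0$ and all partitions $\{B_i\}$ of the complement. Moreover, for nonempty $B$,
\begin{equation}\label{appell}
\E\wick{V_B}=0,\qquad\nabla_M\wick{V_B}=\sum_{j\in B}\nabla_MV_j\,\wick{V_{B\setminus j}},\qquad\cK_B=\E\big(V_j\,\wick{V_{B\setminus j}}\big)\quad(j\in B).
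\end{equation}
Write $k_B=\sum_{j\in B}\zeta_jk_j$. A monomial survives averaging in $g_k$ only if $g_k$ and $\bar g_k$ occur in it equally often. So \eqref{momentum} gives
\begin{equation}\label{support}
\E_M\wick{V_B}=0\ \text{ unless }|k_B|\le nM,\qquad\cK_B=0\ \text{ unless }|k_B|\le nL.
\end{equation}
Call a cumulant block $B$ \emph{high} if all its trees are high. Then $\cK_B=0$ unless $k_B=0$ and $\sum_B\zeta_j=0$, so high blocks have even cardinality. Fix one term of \eqref{cumulant}.

\emph{Step 3: high blocks with two elements.} Let $B=\{1,2\}$ be such a block. The scalar Poincar\'e inequality and \eqref{hyp} give
\[
\big(\E|e\cdot\delta_MV_2|^2\big)^{1/2}\lesssim A_2M^{-\beta}\quad(\|e\|_{\ell^2}=1),\qquad
\big(\E\|\delta_MV_1\|_{\ell^2}^2\big)^{1/2}\lesssim A_1M^{d/2-\beta},
\]
the second because $\nabla_MV_1$ has rank $O(M^d)$. Now $\cK_B=\sum_M\E(\delta_MV_1\,\delta_MV_2)$. By duality in $\xi_2$ and \eqref{beta},
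\[
\|\cK_B\|_{\ell^2}\lesssim A_1A_2\sum_MM^{d/2-2\beta}\lesssim A_1A_2.
\]
The cumulant is supported in $k_1=k_2=:k$, and Cauchy--Schwarz gives
\[
\sum_{\lambda_1,\lambda_2}\jb{\lambda_1}^{-b}\jb{\lambda_2}^{-b}\|\cK_B\|_{\ell^2_k}\lesssim A_1A_2.
\]
So we may fix $\lambda_1,\lambda_2$, which shifts $\nu$, and contract $T$ in $k$ against a function bounded by some $\gamma'$ with $\|\gamma'\|_{\ell^2}\le1$.

The result is a constant multiple of an admissible tensor, with weight $(\gamma+\gamma')/2$. Indeed, if $k$ differs from all other frequencies, then $\{1,2\}$ is bare and we use $\sum\gamma\gamma'\le1$. There are $O(1)$ other values of $k$, and any bare pairing created by deleting $\{1,2\}$ has frequency $k$ and receives the factor $\gamma'(k)$. We eliminate all high two-element blocks in this way.

\emph{Step 4: removing the factors one at a time.} Let $T'$ be any tensor independent of the high Gaussians, and let $B\ne\varnothing$. By \eqref{appell} and \eqref{support},
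\[
T'(\wick{V_B})=\sum_{M>L}\delta_M\big(T'\mathbf 1_{|k_B|\le nM}\big)(\wick{V_B}).
\]
Apply Lemma \ref{poincare} to each term in the Gaussians of frequency $M$, and remove $\E_M$ by Jensen's inequality. By \eqref{appell}, the derivative falls on some $V_j$. The block row and block column then factor into $\nabla_MV_j$, or its transpose, tensored with an identity, and a matrix in which $\xi_j$ is a free variable on the corresponding side. H\"older's inequality gives
\begin{equation}\label{peel}
\big[\|T'(\wick{V_B})\|_*\big]_B\le\rho^C\max_{j,M}A_jM^{-\beta}\Big[\big\|\big(T'\mathbf 1_{|k_B|\le nM}\big)(\wick{V_{B\setminus j}})\big\|_*\Big]_{B\setminus j}.
\end{equation}
The subscripts refer to the leaves of the indicated trees, and no moment is taken when $B\setminus j$ is empty. In the maximum, $j\in B$ and $M$ is the frequency of a high leaf of $\cT_j$. We say that $j$ is \emph{removed at scale} $M_j=M$.

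Iterate \eqref{peel} until $B_0$ is exhausted. For each remaining cumulant block $B$, use \eqref{appell}, \eqref{support} and Cauchy--Schwarz:
\[
\|T'(\cK_B)\|_*\le\big(\E\|V_j\|_{\ell^2}^2\big)^{1/2}\Big(\E\big\|\big(T'\mathbf 1_{|k_B|\le nL}\big)(\wick{V_{B\setminus j}})\big\|_*^2\Big)^{1/2}.
\]
We say that this $j$ is removed at scale $M_j=1$, and we continue with \eqref{peel}. If $B$ is not high, choose $j$ so that $\cT_j$ has a low leaf; the first factor is then at most $A_j$. If $B$ is high, let $M_B$ be the lowest frequency of its leaves and choose $j$ so that $\cT_j$ has such a leaf. The first factor is then at most $A_jM_B^{d/2-\beta}$, and the other indices of $B$ are removed at scales at least $M_B$.

\emph{Step 5: counting.} We are left with an admissible tensor multiplied by indicator functions. Renumber its indices block by block, with the high blocks first and $B_0$ last. Within each block use the reverse of the order of removal.

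The indices $1,\dots,j$ then consist of some complete cumulant blocks and the set from which $j$ was removed. Hence $|\zeta_1k_1+\dots+\zeta_jk_j|\le pnLM_j$. Put $\widetilde M_j=M_B$ if $j$ is the last index of a high block $B$, and $\widetilde M_j=M_j$ otherwise. By Lemma \ref{chain} and \eqref{beta}, our term is bounded by
\[
\rho^C\prod_jA_j\cdot\Gamma^{-1/2}\prod_j\widetilde M_j^{1/(p-1)},\qquad\Gamma=\max_jM_jM_{j+1}.
\]
Group the indices as $(1,2),(3,4),\dots$, possibly with a single index at the end. There are at most $(p-1)/2$ groups, and in each the product of the $\widetilde M_j$ is at most $\Gamma$. This needs checking only at the last index $j$ of a high block. That block has even cardinality at least four, so $j$ is even and $M_{j-1}M_B\le M_{j-1}M_{j-2}\le\Gamma$. Therefore $\prod\widetilde M_j^{1/(p-1)}\le\Gamma^{1/2}$.
\end{proof}

\subsection{Whole forests}
For a set $\cS$ of leaves put
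\[
U(\cS)=w(\{\text{low leaves of }\cS\})\prod_{\lf\in\cS\text{ high}}N_\lf^{-\eps'}.
\]
This also satisfies \eqref{super}.

\begin{prop}\label{forest}
There is a constant $C_1$ such that, on $\Omega_L$, every forest satisfying \eqref{regime} and having $D$ high leaves obeys $[\|\cF\|]_\cF\le\rho^{C_1D}U(\cF)$.
\end{prop}
\begin{proof}
Call a node \emph{active} if it has a high child, or two children that are not low. Let $a(\cdot)$ count the active nodes. At most $D-1$ nodes have two children that are not low. Every other active node is the parent of a maximal high subtree, and there are at most $D$ of these. So $a\le2D-1$.

We first prove by induction on $n$ that open forests satisfying \eqref{regime} obey
\begin{equation}\label{induction}
[\|\cF\|]_\cF\le\Lambda^{1+a(\cF)}U(\cF),\qquad\Lambda=\rho^{C}.
\end{equation}
Let $\cT$ be a tree of $\cF$. Call a leaf \emph{good} if, along the path to it, the side forest at every inactive node has only low leaves. For a good leaf,
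\begin{equation}\label{goodpath}
[P_\lf]_{\cT\setminus\lf}\le\Lambda^{a(\cT)}U(\cT\setminus\lf).
\end{equation}
Indeed, side forests with only low leaves are bounded by the definition of $\Omega_L$. The others are bounded by \eqref{induction}, and the extra factor $\Lambda$ is charged to the active node at which they are attached. (If $\cT$ is a single leaf, $P_\lf=1$.)

Every high leaf is good, and so is every leaf of a low tree. A mixed tree also has a good low leaf. To find it, take a minimal mixed subtree. Its root has a high child and a low child, so it is active. Go to this root, and from there to any leaf under the low child.

Now insert \eqref{goodpath} in \eqref{path}. For a low leaf use \eqref{leaf}. For a high leaf use $N_\lf^{-\alpha}=N_\lf^{-\beta}N_\lf^{-\eps'}$ and
\[
\big[\|f_{N_\lf}\|_{L^2}\big]_{\{\lf\}}\lesssim\sqrt\rho\,N_\lf^{d/2-\beta}N_\lf^{-\eps'}.
\]
We obtain \eqref{hyp} with $A=\rho^{C'}\Lambda^{a(\cT)}U(\cT)$, where $C'$ is independent of $\Lambda$. Proposition \ref{node} gives \eqref{induction} once the exponent in $\Lambda$ is large enough.

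Finally, let $\cF$ be full, and attach it to a root. The same argument shows that $F_\cF$ satisfies \eqref{hyp} in the $Y$ norm, with $A=\rho^{C'}\Lambda^{2D-1}U(\cF)$. Write
\[
\hat F_\cF(k,\lambda)=\E\hat F_\cF(k,\lambda)+\sum_{M>L}\delta_M\hat F_\cF(k,\lambda).
\]
By \eqref{momentum}, the first term vanishes if all leaves are high or if $|k|>nL$, and the term with index $M$ vanishes if $|k|>nM$. Lemma \ref{poincare} for scalars gives $[\hat F_\cF(k,\lambda)]_\cF\le\rho^CA\jb k^{-\beta}$. Since $s-\eps'=\beta-d/2$, Minkowski's inequality yields
\[
[\|\cF\|]_\cF\le\rho^CA\Big(\sum_{\jb k\le nN_*}\jb k^{-d}\sum_\lambda\jb\lambda^{-2b}\Big)^{1/2}\le\rho^{C+C'}A.\qedhere
\]
\end{proof}

\section{Proof of Proposition \ref{key}}\label{resum}
Choose $0<\delta<1$ with $4C_1\delta\le\eps'-\eps$, and let $c=\delta/8$ and $\theta=1/(2C_1)$, where we may assume $C_1\ge1$. The first bound in \eqref{keybounds} fails for some $M$ with probability at most $\sum_Me^{-KM^d/C}$, which is acceptable.

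For a forest write $S=S(\cF)$ and $z=1+\log N_*$. Fix a large constant $z_0$. Call the forest \emph{sparse} if $z>z_0$ and $S\le z^{1+2c}$.

\emph{Step 1: a threshold for each sparse forest.} Let $D(y)=\#\{\lf:z_\lf>y\}$ and $H(y)=\sum_\lf(z_\lf-y)_+$, so that $H'=-D$. There is $y\in[\sqrt z,z/2]$ with
\begin{equation}\label{gap}
yD(y)\le\delta H(y).
\end{equation}
Otherwise $y^\delta H(y)$ would decrease on this interval, giving
\[
S\ge H(\sqrt z)\ge(\sqrt z/2)^\delta\,z/2>z^{1+2c}.
\]
Let $L=L(\cF)$ be the largest dyadic number with $1+\log L\le y$. Then $L\ge z^4$ and $n\le S\le z^2$, so \eqref{regime} holds. There are $D=D(y)\ge1$ high leaves, and \eqref{gap} gives $L^D\le\prod_{\lf\text{ high}}e^{\delta z_\lf}$.

\emph{Step 2: the exceptional event.} Apply Proposition \ref{forest} with $\rho=K^\theta L^2$. By \eqref{super}, on $\Omega_L$ we have
\[
\frac{[\|\cF\|]_\cF}{w(\cF)}\le\prod_{\lf\text{ high}}K^{-1/2}e^{2C_1\delta z_\lf+z_\lf^{1-c}}N_\lf^{\eps-\eps'}\le(CK^{-1/2})^D\le e^{-1}.
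\]
By Markov's inequality, the event $\Omega_{L(\cF)}\cap\{\|\cF\|>w(\cF)\}$ has probability at most $e^{-\rho/n}\le e^{-K^\theta z^4}$.

Cutoffs $R\ge nN_*$ have no effect and can be identified with $\infty$. So the number of sparse forests with a given $N_*$ is at most $(Cz)^{Cn}\le e^{z^3}$. The union of all these events therefore has probability at most $Ce^{-K^\theta}$. We discard it.

\emph{Step 3: induction.} We now prove $\|\cF\|\le w(\cF)$ by induction on $N_*$ and then on $n$. If $\cF$ is sparse, then $\Omega_{L(\cF)}$ holds because $L(\cF)<N_*$, and Step 2 gives the bound.

Suppose $\cF$ is not sparse. In each of its trees, descend from the root by always choosing a child of largest total size. The final leaves and the side forests of these paths split the leaves of $\cF$ into pieces, of total sizes $S_i$. By \eqref{crude}, \eqref{path}, \eqref{leaf} and the induction hypothesis,
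\begin{equation}\label{dense}
\frac{\|\cF\|}{w(\cF)}\lesssim K^{-1/3}S^Ce^{Cz}\exp\Big(S^{1-c}-\sum_iS_i^{1-c}\Big).
\end{equation}
Since $\cF$ is not sparse, $z\le\max(z_0,S^{1/(1+2c)})$. Thus for large $S$ every piece has $S_i\le(1-1/p)S$, and so
\[
\sum_iS_i^{1-c}\ge(1-1/p)^{-c}S^{1-c}.
\]
As $1/(1+2c)<1-c$, the right side of \eqref{dense} is $O(K^{-1/3})$ uniformly in $\cF$. It is less than $1$ for large $K$. \qed

\section{Proof of the main results}\label{proofs}
Take $K=\tau^{-\kappa/(4p)}$. Let $Z$ be the event that \eqref{keybounds} fails, or $\sup|\mu_N|>K$, or $\mu_N$ does not converge. Its probability is as claimed, after decreasing $\theta$. We work outside $Z$, and write $w_0=\prod_\lf KN_\lf^{-\eps}$ for the tree or forest under discussion.

\subsection{Proof of Theorem \ref{main}}
\emph{Step 1: summable bounds.} Let $\cF$ be a full forest. By \eqref{path} and \eqref{keybounds},
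\begin{equation}\label{anyleaf}
\|F_\cF\|_{X^{-b'}}\le N_\lf^{\eps-s}w_0\qquad\text{for every leaf }\lf,
\end{equation}
and the same bound holds for trees in $X^b$. By \eqref{crude}, $\|F_\cF\|_{X^{s-\eps',0}}\lesssim(nN_*)^Cw_0$. Interpolating with $\|\cF\|\le w_0$ gives
\begin{equation}\label{negative}
\|F_\cF\|_{X^{s-\eps',-b'}}\lesssim(nN_*)^{C\kappa}w_0.
\end{equation}

Fix $s'<s$ and a leaf $\lf_*$ of frequency $N_*$. We claim that
\begin{equation}\label{summable}
\|F_\cF\|_{X^{s',-b'}}\lesssim_{s'}n^CK^nN_*^{-\min(s-s',\eps/3)}\prod_{\lf\ne\lf_*}N_\lf^{-\eps/3}.
\end{equation}
If all other leaves have frequency at most $N_*/(4n)$, then $F_\cF$ is supported in $\jb k\sim N_*$, and we use \eqref{anyleaf} with $\lf_*$. Otherwise \eqref{negative} bounds the norm by $C(nN_*)^{4\eps/3}w_0$, and two leaves of frequency at least $N_*/(4n)$ absorb the power of $N_*$.

The bound \eqref{summable} is uniform in the cutoffs, and it implies the same bound for trees in $X^{s',b}$. Its sum over all shapes with $n$ leaves and all leaf frequencies is $O_{s'}((CK)^n)$.

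\emph{Step 2: convergence.} For $N\le\infty$ define
\begin{equation}\label{series}
v_N=\sum_\cT a_N(\cT)v_\cT,\qquad a_N(\cT)=\prod_{\text{nodes}}C_0\tau^\kappa a_q\mu_N^{(p-q)/2}.
\end{equation}
The sum is over trees with all cutoffs equal to $N$ and all $N_\lf\le N$, and $q$ is the number of children of the node. Each factor is at most $K^{-2p}$ in absolute value, so $|a_N(\cT)|\le K^{-2(n-1)}$. The series therefore converges absolutely in $X^{s',b}$.

For finite $N$ its sum satisfies $v_N=e^{it\Delta}\Pi_Nf+\Pi_N\cI_\tau\cN(v_N;\mu_N)$. So it coincides on $J$ with the solution of \eqref{gauged}. For a fixed shape and fixed leaf frequencies, $v_\cT$ does not depend on $N$ once $N\ge nN_*$, and $a_N\to a_\infty$. By dominated convergence, $v_N\to v:=v_\infty$ in $X^{s',b}$.

The function $\Pi_Nv$ is given by a series of the same kind, with cutoff $N$ at the root only. Let $\psi_N$ be either $v_N$ or $\Pi_Nv$, and expand $\cN_q(\psi_N)$ and $\cG_{q-1}(\psi_N)$ into sums over forests. For the first use \eqref{summable}. For the second, apply the operator bound in \eqref{keybounds} to the constant function $1$. Dominated convergence shows that
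\begin{equation}\label{limits}
\cN_q(\psi_N)\text{ converges in }X^{s',-b'},\qquad\cG_{q-1}(\psi_N)\text{ converges in }H^{-b'}_t,
\end{equation}
and that the limits do not depend on the choice of $\psi_N$. In particular $\phi_N$ converges locally in $H^b_t$ to a real function $\phi$. Hence $u_N\to u:=e^{-i\phi}v$ in $C^0_tH^{s'}_x(J)$, which is (1).

\emph{Step 3: the nonlinearity.} By \eqref{split}, on $J$,
\begin{align*}
W^p(u_N;\sigma_N)&=e^{-i\phi_N}\big(\cN(v_N;\mu_N)+\cG(v_N;\mu_N)v_N\big),\\
W^p(\Pi_Nu;\sigma_N+\Phi_N)&=e^{-i\phi}\big(\cN(\Pi_Nv;\mu_N)+\cG(\Pi_Nv;\mu_N)\Pi_Nv\big).
\end{align*}
Multiplication maps $H^b_t\times H^{-b'}_t$ to $H^{-b'}_t$. So by \eqref{limits} both expressions converge to the same limit in $X^{s',-b'}$, locally in time, with or without $\Pi_N$ in front. Passing to the limit in \eqref{trunc} gives the equation for $u$.

Omitting $\Phi_N$ on the left of the second identity replaces $\mu_N$ by $\mu_N+\Phi_N$ on the right. On $J$ we have $\Phi_N=\|\Pi_Nv\|_{L^2}^2-\|v_N\|_{L^2}^2$, so \eqref{literal} follows if this difference tends to $0$ in $H^b_t$. That is clear for $s>0$.

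For $s_{pr}/2<s\le0$, choose $-s<s_1<\eps$. A tree that is not a leaf has at least three leaves. Apply \eqref{anyleaf} with a lowest leaf $\lf$. The top leaf absorbs $N_*^{s_1}$, and a third leaf absorbs $N_\lf^{-s}$, in both cases with a power to spare. Thus $y_N=v_N-e^{it\Delta}\Pi_Nf$ converges in $X^{s_1,b}$ to $y=v-e^{it\Delta}f$. Since $f\in H^{-s_1}$,
\[
\|\Pi_Nv\|_{L^2}^2-\|v_N\|_{L^2}^2=2\operatorname{Re}\jb{e^{it\Delta}f,\Pi_Ny-y_N}+\|\Pi_Ny\|_{L^2}^2-\|y_N\|_{L^2}^2\to0\quad\text{in }H^b_t.
\]
This proves (2).

\emph{Step 4: the expansion.} Given $s_1\ge0$, let $\mathcal R$ be the sum of the terms of $v$ with $S>D_1z$, where $D_1$ is large. By \eqref{anyleaf}, their norms in $X^{s_1,b}$ are at most $(nN_*)^{C+s_1}w_0$. Moreover
\[
K^{-n/2}\prod_\lf N_\lf^{-\eps/2}\le e^{-\eps S/2}\le N_*^{-\eps D_1/2}.
\]
So the series for $\mathcal R$ converges in $X^{s_1,b}$. For each $N$, only finitely many of the other trees have $N_*=N$. Each has at most $D_1/\delta_0$ leaves of frequency above $N^{\delta_0}$. Summing over the remaining leaves gives the tensors in \eqref{expansion}, since $\mu_\infty$ depends only on the moduli. \qed

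\subsection{Proof of Theorem \ref{counter}}
Write $s=-\frac12+\eta$ with $\eta<1/100$, so that $\eps_0=\eta$ and $2\alpha=d-1+2\eta$. We have
\[
W^3(\Pi_Nu;\sigma_N)=W^3(\Pi_Nu;\sigma_N+\Phi_N)+2\Phi_N\Pi_Nu.
\]
The zero Fourier mode of $u$ is continuous and almost surely nonzero at $t=0$. Testing against a nonnegative function of $t$ supported near $0$, we see that it suffices to prove
\begin{equation}\label{flux}
\Phi_N(t)\ge2t^2N^{1-6\eta}-\mathcal E_N(t),\qquad\|\mathcal E_N\|_{L^1(J)}=o(N^{1-6\eta}).
\end{equation}

\emph{Step 1: reduction to an expectation.} Here constants may depend on $\eta$ and $\tau$. Let $M$ be the lowest leaf frequency of a tree. By \eqref{anyleaf} and \eqref{negative},
\[
\|\Pi_Nv_\cT\|_{X^b}\lesssim n^C\min(N,M)^{1/2}\prod_\lf KN_\lf^{-0.98\eta}.
\]
Let $y^{(j)}$ be the sum of the terms of $v$ with $j$ nodes, that is, $2j+1$ leaves. Take a factor $M^{-0.9\eta}$ from each of $\min(n,7)$ leaves and sum. This gives
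\[
\|\Pi_Ny^{(j)}\|_{X^b}\lesssim N^{\frac12-0.9(2j+1)\eta}\quad(j\le2),\qquad
\Big\|\Pi_N\sum_{j\ge3}y^{(j)}\Big\|_{X^b}\lesssim N^{\frac12-6.3\eta}.
\]
Hence $\Phi_N=Q_N+O(N^{1-7.2\eta})$, where
\[
Q_N=2\operatorname{Re}\jb{\Pi_Ny^{(0)},y^{(1)}+y^{(2)}}+\|\Pi_Ny^{(1)}\|_{L^2}^2.
\]
Now use Proposition \ref{key} for all large $K$, with $\tau$ fixed. Together with \eqref{path}, it bounds all moments of $N^{-1/2}\|\Pi_Ny^{(j)}\|_{X^b}$ and of $\|\nabla y^{(j)}\|_{\ell^2\to X^b}$ for $j\le2$. The Poincar\'e inequality gives $\operatorname{Var}Q_N(t)\lesssim N$. By Borel--Cantelli, $\|Q_N-\E Q_N\|_{L^1(J)}=O(N^{3/4})$ almost surely. Here and below $\E$ is the full expectation.

\emph{Step 2: the expectation.} This is the classical second-order computation of wave turbulence, carried out for truncated data before passing to the limit. Write $k_1=k_0+a$, $k_3=k_0+a'$, $k_2=k_0+a+a'$ and $\mathsf n_j=\jb{k_j}^{-2\alpha}$. The only paired term of $\cN_3$ is $-|v_k|^2v_k$, so
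\[
\partial_t|v_{k_0}|^2=2\operatorname{Im}\sum_{a,a'\ne0}\bar v_{k_0}v_{k_1}\bar v_{k_2}v_{k_3}.
\]
The quartic terms have mean zero. In the sextic terms one factor is replaced by its first iterate. Since no two of the $k_j$ are paired, the three Gaussians in that iterate must be contracted with the other three factors, which can be done in two ways. Integrating in time gives
\begin{gather*}
\E Q_N(t)=2\sum_{\ell\in\Z}\frac{\sin^2\ell t}{\ell^2}\,\Sigma_N(\ell),\qquad
\Sigma_N(\ell)=\sum_{\jb{k_0}\le N}\ \sum_{\substack{a,a'\ne0\\a\cdot a'=\ell}}\cC,\\
\cC=\mathsf n_0\mathsf n_1\mathsf n_2\mathsf n_3\big(\mathsf n_0^{-1}-\mathsf n_1^{-1}+\mathsf n_2^{-1}-\mathsf n_3^{-1}\big),
\end{gather*}
where the coefficient is $t^2$ for $\ell=0$.

Let $L_1\le L_2\le L_3\sim L_4$ be the dyadic sizes of the $\jb{k_j}$, so that $L_1\lesssim N$. Fix the smallest frequency and apply Lemma \ref{count}. The terms with given sizes contribute $O_\eta(L_1(L_2L_3)^{-\eta})$ to $\Sigma_N(\ell)$. So $|\Sigma_N(\ell)|\lesssim_\eta N$, and the terms with $|\ell|>N^{1/2}$ or $L_3\le N^{1/2}$ contribute $O_\eta(N^{1/2})$ to $\E Q_N$. To obtain \eqref{flux}, it remains to show that for $|\ell|\le N^{1/2}$ and large $N$, the terms of $\Sigma_N(\ell)$ with $L_3>N^{1/2}$ sum to at least $N^{1-6\eta}$.

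\emph{Step 3: the sign.} In this step constants depend only on $d$. Let $a$ be a multiple of the primitive vector $a_0$. The solutions $a'$ of $a\cdot a'=\ell$, if any, form a coset of a lattice of rank $d-1$ and covolume $|a_0|$. This lattice has a fundamental domain of diameter $O(|a_0|)$. Summing over $a$, we find that for $A\le A'$ there are $O((AA')^{d-1})$ solutions with $|a|\le A$ and $|a'|\le A'$. Using only primitive $a$, there are $\gtrsim A^{2d-2}$ solutions with $|a|\sim|a'|\sim A$ when $A$ is large and $A\ge|\ell|$.

First consider the terms with $|a|,|a'|\ge C_2N$, where $C_2$ is large, and say $|a|\le|a'|$. We have $\jb{k_0}^2+\jb{k_2}^2=\jb{k_1}^2+\jb{k_3}^2+2\ell$. Since $\alpha\ge3/2$, convexity of $x^\alpha$ gives
\[
\mathsf n_0^{-1}-\mathsf n_1^{-1}+\mathsf n_2^{-1}-\mathsf n_3^{-1}\ge\big(C^{-1}|a|^2-C|\ell|\big)|a'|^{2\alpha-2}>0.
\]
So all these terms are positive, and $\cC\gtrsim\mathsf n_0A^{-4\alpha}$ when $|a|\sim|a'|\sim A$. Summing over dyadic $A$, their total is
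\[
\gtrsim\sum_{\jb{k_0}\le N}\mathsf n_0\sum_{A\gtrsim N}A^{-4\eta}\gtrsim\eta^{-1}N^{1-6\eta}.
\]

In the remaining terms $L_2\lesssim N$. If $L_2\ll L_3$, the two smallest frequencies are adjacent vertices of the parallelogram $k_0k_1k_2k_3$, for otherwise $|\ell|\sim L_3^2$. The two largest are then also adjacent, and they differ by $O(L_2)$. So in all cases there are $O(L_1^d(L_2L_3)^{d-1})$ terms with given sizes. By the mean value theorem applied to the two largest frequencies,
\[
|\cC|\lesssim(L_1L_2L_3)^{-2\alpha}L_2/L_3.
\]
These terms therefore contribute at most
\[
C\sum_{L_1\le L_2\lesssim N}\ \sum_{L_3\ge L_2}L_1(L_1L_2L_3)^{-2\eta}\frac{L_2}{L_3}\lesssim N^{1-6\eta}.
\]
For small $\eta$ the positive terms dominate, and \eqref{flux} follows. \qed

\section{Final remarks}
We have treated only Theorem 1.1 of \cite{DNY}. That paper also proves a long-time result for homogeneous data, which is not considered here.

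For general $p$, power counting suggests that the mass crossing frequency $N$ has size $N^{-2ps-2}$. For $p=3$ this is the quantity $N^{1-6\eta}$ in \eqref{flux}. We therefore expect \eqref{literal} to hold for $s>-1/p$ and to fail for most smaller $s$. We have not proved this.

\end{document}
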